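\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{res}{1em}{.5em}{\itshape}{}{}{:}{.5em}{\textbf{(#2)}\ \textsc{#1}}
\theoremstyle{res}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\Gr}{\mathit{Gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
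\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\epsilon}

\title{Link homology for minuscule representations\\ from the symplectic geometry of rational loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Kamnitzer showed that the spaces underlying symplectic Khovanov homology have analogues for every complex simple group and every sequence of minuscule representations of its Langlands dual, and he proposed to obtain link invariants from their Floer theory. We construct these invariants, with coefficients in $\Z/2$. The spaces consist of rational loops in the group, and the unitary loops form a Lagrangian submanifold. We prove that the Floer cohomology of this submanifold with its image under braid monodromy depends only on the coloured link obtained by closing the braid. The proof deforms the K\"ahler form to one whose monodromy is an explicit product of soliton scattering maps. In rank one we recover the invariant of Seidel and Smith. For every group and every minuscule colour, the invariant detects the unknot.
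\end{abstract}

\section{Introduction}

The Jones polynomial is the first member of a family of link invariants, indexed by simple Lie algebras and their representations. The same is true of its categorification \cite{khovanov}: Khovanov and Rozansky \cite{kr} treated $\mathfrak{sl}_n$, and Webster \cite{webster} gave an algebraic construction in all types (see also \cite{ber} for spin representations). On the side of symplectic geometry, the family has been much shorter. Seidel and Smith \cite{ss} regard a braid as a loop in configuration space, apply the monodromy of a symplectic fibration over that space to a Lagrangian submanifold in a fibre, and take Floer cohomology. The result $\Kh_{\mathrm{symp}}$ is a link invariant, which over $\Q$ is Khovanov homology with its bigrading collapsed \cite{as}. Manolescu \cite{manolescu} extended the construction to the standard representation of $\mathfrak{sl}_n$, and raised the question of other Lie algebras and representations.

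In 2008 Kamnitzer \cite{kamnitzer} found the right spaces. Let $G$ be a complex simple group of adjoint type. A minuscule coweight $\lambda$ of $G$ is the highest weight of a minuscule representation $V_\lambda$ of the dual group. These are the exterior powers in type $A$, the spin representation in type $B$, the vector representation in type $C$, the vector and half-spin representations in type $D$, the two $27$-dimensional representations of $E_6$, and the $56$-dimensional one of $E_7$. To each configuration of points coloured by such coweights, Kamnitzer attaches a smooth affine variety inside the Beilinson--Drinfeld Grassmannian, whose middle cohomology is the space of invariants in the tensor product of the $V_\lambda$. He left open the problem of constructing link homologies from these varieties. The purpose of this paper is to solve that problem.

Here is the construction in brief. Let $\kappa$ be an oriented link with a minuscule coweight on each component, and write $\lambda$ for the colouring. Present $\kappa$ as the closure of a braid on $m$ strands, realised by a small loop $\beta$ of configurations in the upper half plane, based at $w$. Add the $m$ complex conjugate points $\bar w$, with the dual colours, and keep them fixed. Kamnitzer's variety $Y$ for these $2m$ points consists of rational maps $\C\mathbb{P}^1 \to G$ with prescribed singularities. The maps which are unitary along the real line form a Lagrangian submanifold $L$, a product of compact Hermitian symmetric spaces. K\"ahler parallel transport along $\beta$ gives a second one, and we put
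\[
 \Kh_G^*(\kappa,\lambda) = HF^{*+d(\beta)}(L,h_\beta(L)).
\]
The integer $d(\beta)$ is a weighted count of strands and crossings, given in \eqref{eq:shift}. Floer cohomology has coefficients in $\F = \Z/2$ throughout.

\begin{Theorem} \label{th:main}
For every $G$, the finite-dimensional $\Z$-graded vector space $\Kh^*_G(\kappa,\lambda)$ is, up to isomorphism, an invariant of the coloured oriented link $(\kappa,\lambda)$.
\end{Theorem}

The unknot is assigned the cohomology of the flag variety $G/P_\lambda$, which has dimension $\dim V_\lambda$. There is a spectral sequence of Lee type (Proposition \ref{th:lee}), and $G = PGL_2$ gives back $\Kh_{\mathrm{symp}}$ (Proposition \ref{th:rank-one}). Our second result shows that each of the new invariants carries substantial information.

\begin{Theorem} \label{th:detect}
For every $G$, every minuscule $\lambda$ and every knot $\kappa$,
\[
 \dim \Kh_G(\kappa,\lambda) \;\geq\; \dim V_\lambda - 2 + \dim_\Q \Kh(\kappa;\Q),
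\]
where the last term is Khovanov homology. Moreover, $\dim \Kh_G(\kappa,\lambda) = \dim V_\lambda$ if and only if $\kappa$ is the unknot.
\end{Theorem}

This comes from a rank inequality for Levi subgroups. For Manolescu's invariants, an inequality of that kind was recently proved by Alishahi, Hendricks and Mak \cite{ahm}. We use the general localization theorem from their preprint, together with \cite{as} and \cite{km}. Theorem \ref{th:main} does not depend on these results.

Like those of \cite{ss,manolescu}, our groups have a single grading. We therefore do not recover the quantum link polynomials as Euler characteristics, and we prove no comparison with \cite{webster}. A different, bigraded, Floer-theoretic proposal for minuscule representations is due to Aganagic \cite{aganagic2,aganagic3}, and uses Landau--Ginzburg models on multiplicative Coulomb branches. It has been identified with Khovanov homology for $\mathfrak{sl}_2$ \cite{ls}; we are not aware of a complete proof of its invariance in general type.

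The main difficulty in Theorem \ref{th:main} is the second Markov move. In \cite{ss,manolescu} it is handled by a close study of the singularity which appears when three points collide. For general colours that singularity has many strata, and we avoid it altogether. From \cite{ss} we keep the monodromy construction and the use of simultaneous resolution. Here the resolution is provided by factoring a unitary loop into elementary ones, and it bounds the speed of parallel transport. The new step is to deform the K\"ahler form, through forms which tame the complex structure, to the product form in the factorization coordinates, the factors being ordered by the heights of their singular points. Parallel transport then becomes trivial except when two points are at the same height. At that moment two factors have to be exchanged, and the exchange map is the one which describes the collision of two matrix solitons. The Markov move comes down to the fact that this map can also be read sideways. The argument takes place in a compactification of $Y$, and an area estimate (Proposition \ref{th:area}) is needed to bring it back to $Y$ itself.

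\section{Geometry of rational loops} \label{sec:loops}

This section describes Kamnitzer's varieties in terms of loops, and introduces the two symplectic forms that we need. The first two subsections are standard loop group theory \cite{ps}.

\subsection{Factorization}

Let $K \subset G$ be a maximal compact subgroup, with maximal torus $T$ and Weyl group $W$. Write $(\xi,\xi')$ for the Killing form of $\g$, and $\xi \mapsto \xi^*$ for the antilinear involution which is $-1$ on $\kk$. Then $\langle \xi,\xi' \rangle = (\xi,\xi'^*)$ is a hermitian inner product. A \emph{colour} is a nonzero dominant coweight $\lambda \in i\mathfrak{t}$ such that $\ad\lambda$ has eigenvalues $-1,0,1$. Let $M_\lambda \subset i\kk$ be its $K$-orbit. For $x \in M_\lambda$, we denote the eigenspaces of $\ad x$ by $\g_k(x)$, and the components of $\xi \in \g$ by $\xi_k$. The parabolic subalgebra $\pp_x = \g_{-1}(x) \oplus \g_0(x)$ has nilradical $\nn_x = \g_{-1}(x)$. The map $x \mapsto \pp_x$ identifies $M_\lambda$ with a flag variety $G/P_\lambda$, with tangent spaces $\g/\pp_x = \g_1(x)$. We write $d_\lambda$ for its complex dimension. It is a Hermitian symmetric space with minimal Chern number at least $2$, and is built from $|W\lambda| = \dim V_\lambda$ even-dimensional cells.

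Let $\omega_\lambda$ be the unique $K$-invariant two-form on $M_\lambda$ in the class $2c_1$. Then
\begin{equation} \label{eq:kks}
 \omega_\lambda(v,v') = -c \im \langle v,v' \rangle \qquad (v,v' \in \g_1(x)),
\end{equation}
with $c>0$ independent of $\lambda$. Indeed, $\im\langle \xi_1,\xi_1'\rangle$ is a fixed multiple of the Kirillov form $(x,[\xi,\xi'])$, $\xi,\xi' \in \kk$. The class of the latter corresponds to the character $(\lambda,\cdot) = 2\sum_{\alpha(\lambda) = 1} \alpha$, that is, to $2c_1$.

For $z$ in the upper half plane $\HH$ and $x \in M_\lambda$, put
\[
 b_z(\zeta) = \frac{\zeta - z}{\zeta - \bar z}, \qquad
 \gamma_{z,x}(\zeta) = b_z(\zeta)^x = \exp(x \log b_z(\zeta)) \in G.
\]
Take distinct points $z = (z_1,\dots,z_m)$ in $\HH$, with colours $\lambda_1,\dots,\lambda_m$, and write $M = \prod_j M_{\lambda_j}$. Let $\OO_j$ be the ring of holomorphic germs at $z_j$. Define $X_z$ to be the set of rational maps $g$ from $\C\mathbb{P}^1$ to $G$ such that $g(\infty) = 1$ and $g(\R) \subset K$, whose only singularities in $\HH$ are the $z_j$, and whose germ at $z_j$ lies in $G(\OO_j)(\zeta - z_j)^{\lambda_j}G(\OO_j)$. Since $\lambda_j$ is minuscule, the coset $a\,(\zeta - z_j)^{\lambda_j} G(\OO_j)$ depends only on $a(z_j) \in G/P_{\lambda_j}$, and determines it. So $g$ defines points $p_j \in M_{\lambda_j}$.

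\begin{Lemma} \label{th:factor}
The map $p = (p_1,\dots,p_m): X_z \to M$ is bijective. Every $g \in X_z$ is uniquely a product
\begin{equation} \label{eq:factor}
 g = \gamma_{z_1,x_1} \cdots \gamma_{z_m,x_m}, \qquad x \in M,
\end{equation}
and $x \mapsto p$ is a diffeomorphism.
\end{Lemma}

\begin{proof}
If $g$ and $g'$ have the same $p$, then $g^{-1}g'$ is regular on the closed upper half plane. By reflection it is regular everywhere, hence equal to $1$. For a product \eqref{eq:factor} we have
\begin{equation} \label{eq:triangular}
 p_j = (\gamma_{z_1,x_1} \cdots \gamma_{z_{j-1},x_{j-1}})(z_j) \cdot x_j,
\end{equation}
in terms of the action of $G$ on $G/P_{\lambda_j}$. These equations can be solved successively for $x_1,\dots,x_m$.
\end{proof}

We make $X_z$ a complex manifold by means of $p$. This structure does not depend on the ordering of the points. The coordinates $x$ do depend on it, and they are not holomorphic.

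\subsection{A projective embedding}

Let $H \subset L^2(\R;\g)$ be the Hardy space of $\HH$. Let $\Gr$ be the Grassmannian of closed subspaces $V \subset H$ of codimension $r = m \dim \g$. We identify $H/V$ with the orthogonal complement $\KK \subset H$ of $V$. The line bundle $E = \Lambda^r\KK \subset \Lambda^r H$ carries the connection given by orthogonal projection, whose Chern form is the Fubini--Study form $\omega_{FS}$. Multiplication by $\Theta_j = b_{z_j}^{1+\ad x_j}$ is an isometry of $H$ onto a subspace of codimension $\dim \g$. Define
\begin{equation} \label{eq:iota}
 \iota: \HH^m \times M \longrightarrow \Gr, \qquad \iota(z,x) = \Theta_1 \cdots \Theta_m H.
\end{equation}
Each $\Theta_j$ depends smoothly on $(z_j,x_j)$ in the $L^\infty$-norm. Hence \emph{$\iota$ is smooth everywhere, even where some of the $z_j$ coincide}. This is the form in which simultaneous resolution enters our argument.

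If the points are distinct, a look at the germs gives
\[
 \iota(z,x) = \{ f \in H \,:\, f(z_j) \in \nn_{p_j},\ f'(z_j) \in \pp_{p_j} \text{ for all } j \}.
\]
So $\iota$ is then a holomorphic embedding of $X_z$, independent of the ordering, and
\begin{equation} \label{eq:model}
 \KK|X_z \cong \textstyle\bigoplus_j \big(\g/\nn_{p_j} \oplus \g/\pp_{p_j}\big).
\end{equation}
Since $\nn_p$ is dual to $\g/\pp_p$, the bundle $E|X_z$ is the square of the anticanonical bundle. The K\"ahler form $\omega^1 = \iota^*\omega_{FS}$ therefore represents $2c_1(X_z)$.

Let $w$ be a second configuration with the same colours, and $\bar X_w$ the manifold $X_w$ with its complex structure and symplectic form reversed. The determinant of the projection
\begin{equation} \label{eq:projection}
 \KK_{g'} \longrightarrow H/\iota(g) = \KK_g, \qquad (g,g') \in X_z \times \bar X_w,
\end{equation}
is a holomorphic section $\theta$ of $E \boxtimes \bar E$. Let $D$ be its zero divisor, and $Y_{z,w}$ the complement of $D$. This is an affine variety, on which a positive multiple of $-\log|\theta|$ is an exhausting K\"ahler potential.

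\begin{Lemma} \label{th:kamnitzer}
$Y_{z,w}$ is Kamnitzer's variety for the points $z_j$ with colours $\lambda_j$ and the points $\bar w_j$ with the dual colours.
\end{Lemma}

\begin{proof}
The germs of $g$ at the $z_j$, and of $g'$ at the $\bar w_j$, run through all Hecke modifications of the trivial $G$-bundle on $\C\mathbb{P}^1$ of the given types. Kamnitzer's variety is by definition the locus where the modified bundle $\mathcal{P}$ is trivial. Let $\Theta,\Theta'$ be the products in \eqref{eq:iota} for $g,g'$. The kernel of \eqref{eq:projection} consists of the rational $f$, vanishing at $\infty$, such that $\Theta^{-1}f$ is regular in the closed upper half plane and $\Theta'^{-1}f$ in the closed lower one. This is $H^0(\ad\mathcal{P} \otimes \OO(-1))$. By Grothendieck's classification of bundles on $\C\mathbb{P}^1$, it vanishes exactly when $\mathcal{P}$ is trivial.
\end{proof}

By trivializing $\mathcal{P}$, one can view a point of $Y_{z,w}$ as a single rational map with value $1$ at $\infty$ and $2m$ singularities. The unitary maps form the diagonal
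\[
 L \subset Y_{w,w} \subset X_w \times \bar X_w.
\]
For a symplectomorphism $\phi$ of $X_w$, we write $L_\phi = \{(\phi(g),g)\}$.

\subsection{The product form}

We call $y_j = \im z_j$ the \emph{height} of $z_j$. Let $\omega_j$ be the pullback of $\omega_{\lambda_j}$ by the coordinate $x_j$.

\begin{Lemma} \label{th:sklyanin}
The form $\sum_j y_j\omega_j$ on $X_z$ is independent of the ordering of the points, and tames the complex structure $J$.
\end{Lemma}

\begin{proof}
Put $\{f,h\} = \im \int_\R (f,h)\,d\zeta$ on $L^2(\R;\g)$. This pairing vanishes on $\kk$-valued functions. By Cauchy's theorem, the integral itself vanishes on $H$, on $H_g = \Ad(g)H$, and on $H_g^\perp = H_g^*$.

A tangent vector $v$ at $g \in X_z$ gives a $\kk$-valued function $a_v = dg(v)\,g^{-1}$. A rational $f \in H$ gives a tangent vector $v(f)$, by letting $f(z_j)$ act on $p_j$. All tangent vectors arise in this way, and $Jv(f) = v(if)$. Let $g_s \in X_z$ have coordinates $\exp(sf(z_j))\,p_j$. Then $g_s^{-1}\exp(sf)\,g$ is regular on the closed upper half plane and equal to $1$ at $\infty$. Differentiating, we get
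\begin{equation} \label{eq:dressing}
 f - a_{v(f)} \in H_g.
\end{equation}
Write $f = f_0 + n$ with $f_0 \in H_g$ and $n \in H_g^\perp$. The only $\kk$-valued solution of \eqref{eq:dressing} is $a_{v(f)} = n - n^*$. If $n = 0$, then $f(z_j) \in \pp_{p_j}$ for all $j$, so $v(f) = 0$.

Define $\sigma(v(f),v) = \{f,a_v\}$. Expanding $\{f - a_{v(f)},h - a_{v(h)}\} = 0$ gives $\{f,a_{v(h)}\} = -\{h,a_{v(f)}\}$. So $\sigma$ is a well-defined two-form, and its definition involves no ordering. Since $2\int (f_0,n) = \int (f,f) = 0$, we have
\[
 \sigma(v(f),Jv(f)) = -\{if,n-n^*\} = -\mathrm{Re}\int (f_0+n,n-n^*) = \|n\|^2.
\]
Hence $\sigma$ tames $J$.

It remains to compute $\sigma$ in the coordinates $x$. Suppose first that $m = 1$, and let $v$ be the infinitesimal rotation of $x$ by $\xi \in \kk$. Then $a_v = (1-b_z)\xi_1 + (1-b_z^{-1})\xi_{-1}$. Its only pole in $\HH$ comes from $1 - b_z^{-1} = -2iy/(\zeta-z)$, so
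\[
 \sigma(v(f),v) = 4\pi y \im (f(z),\xi_{-1}) = -4\pi y \im \langle f(z)_1,\xi_1 \rangle.
\]
By \eqref{eq:kks}, $\sigma = (4\pi/c)\,y\,\omega_\lambda$. In general, write $g = \gamma\tilde g$ with $\gamma = \gamma_{z_1,x_1}$, so that $dg\,g^{-1} = d\gamma\,\gamma^{-1} + \Ad(\gamma)(d\tilde g\,\tilde g^{-1})$. Since $x_1 = p_1$, the vector $v(f)$ moves $\gamma$ as $f$ does. By \eqref{eq:dressing} and the uniqueness of its solution, it moves $\tilde g$ as
\[
 \tilde f = \Ad(\gamma)^{-1}\big(f - d\gamma(v(f))\,\gamma^{-1}\big) \in H
\]
does. Moreover $\{f,\Ad(\gamma)(d\tilde g\,\tilde g^{-1})\} = \{\tilde f,d\tilde g\,\tilde g^{-1}\}$. So $\sigma$ is the sum of the forms for $\gamma$ and $\tilde g$, and by induction $\sigma = (4\pi/c)\sum_j y_j\omega_j$.
\end{proof}

The class of this form varies with the heights. To keep it constant we drop the weights, which is permissible for the right ordering.

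\begin{Lemma} \label{th:tame}
If $y_1 \leq \dots \leq y_m$, then $\omega^0 = \sum_j \omega_j$ tames $J$. It represents $2c_1(X_z)$.
\end{Lemma}

\begin{proof}
The form $\sigma_k = \sum_{j \leq k} y_j\omega_j$ is the pullback of a taming form under the holomorphic projection to $(p_1,\dots,p_k)$. Now
\[
 \omega^0 = y_m^{-1}\sigma_m + \textstyle\sum_{k<m} (y_k^{-1} - y_{k+1}^{-1})\,\sigma_k,
\]
which proves taming. Consequently $J$ has the same first Chern class as the product structure in the coordinates $x$.
\end{proof}

\subsection{Exchanging two factors}

Take $z_1 \neq z_2$ of the same height $y$, and put $\eps = (z_2-z_1)/y \in \R \setminus \{0\}$. By Lemma \ref{th:factor}, the equation
\begin{equation} \label{eq:exchange}
 \gamma_{z_1,x_1}\gamma_{z_2,x_2} = \gamma_{z_2,x_1'}\gamma_{z_1,x_2'}
\end{equation}
defines a $K$-equivariant diffeomorphism
\[
 R_\eps: M_{\lambda_1} \times M_{\lambda_2} \longrightarrow M_{\lambda_2} \times M_{\lambda_1}, \qquad (x_1,x_2) \longmapsto (x_1',x_2').
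\]
By Lemma \ref{th:sklyanin}, it is symplectic for the product forms. To make it explicit, write
\[
 \mu = x_1+x_2, \qquad \eta = \tfrac12(x_1-x_2), \qquad \eta' = \tfrac12(x_1'-x_2'), \qquad A = \ad\mu.
\]
The operator $A$ is self-adjoint, with spectrum in $[-2,2]$.

\begin{Lemma} \label{th:exchange}
(i) $x_1'+x_2' = \mu$, and $(A-i\eps)\eta' = (A+i\eps)\eta$.

(ii) Suppose that $\lambda_1 = \lambda_2 = \lambda$, and put $Q = M_\lambda \times \bar M_\lambda$. Then \eqref{eq:exchange} is equivalent to $(x_2',x_2) = S(x_1',x_1)$, where $S$ is an antisymplectic diffeomorphism of $Q$ which fixes the diagonal pointwise.
\end{Lemma}

\begin{proof}
After a real affine change of $\zeta$, we may assume that $z_1 = i - \eps/2$ and $z_2 = i+\eps/2$. Near $\infty$, the logarithm of the left side of \eqref{eq:exchange} is $-2i\mu\zeta^{-1} - 2\nu\zeta^{-2} + \cdots$, where
\begin{equation} \label{eq:nu}
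 \nu = [x_1,x_2] + \tfrac{i\eps}{2}(x_2-x_1) = -(A+i\eps)\eta.
\end{equation}
The right side has the same expansion, with $x'$ for $x$ and $-\eps$ for $\eps$. This proves (i).

The loop \eqref{eq:exchange} has $(p_1,p_2) = (x_1,x_1')$, so these are global coordinates on the graph of $R_\eps$. The inverse loop is $\gamma_{z_2,-x_2}\gamma_{z_1,-x_1} = \gamma_{z_1,-x_2'}\gamma_{z_2,-x_1'}$, so the same holds for $(x_2,x_2')$. Hence $S$ is a well-defined diffeomorphism. It is antisymplectic because the graph of $R_\eps$ is Lagrangian in $Q \times Q$. Finally, $x_1 = x_2 = x_1' = x_2'$ solves \eqref{eq:exchange}.
\end{proof}

\begin{Remark}
Exchanging factors of rational loops is a classical device in soliton theory \cite{tu,gv}. That it is symplectic is explained by Poisson--Lie theory \cite{rv}, and the definition of $\sigma$ above is modelled on the dressing action \cite{lw}. Property (ii) is a smooth version of the biquandle axioms, which have been used to build combinatorial link invariants from set-theoretic solutions of the Yang--Baxter equation \cite{fjk,ces}. The taming property is what connects all this with K\"ahler monodromy.
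\end{Remark}

\section{Monodromy of small braids}

We now interpolate between the K\"ahler monodromy and a product of maps $R_\eps$, without letting the graph leave $Y$. We then show that for the second map, the intersection number of a strip with $D$ can be read off from its area.

\subsection{Parallel transport}

Let $\beta$ be a smooth loop of unordered coloured configurations in $\HH$, based at $w$. The closed form $\iota^*\omega_{FS}$ defines a symplectic connection on the family of compact manifolds $X_{\beta(s)}$. Denote its monodromy by $\phi_\beta$. On the family $Y_{\beta(s),w}$, K\"ahler parallel transport moves the first factor only, and is defined as long as it avoids $D$. When it is defined on $L$, we therefore have $h_\beta(L) = L_{\phi_\beta}$.

Call $\beta$ \emph{generic} if the heights are distinct except at finitely many times, other than the initial one, at each of which exactly two heights cross transversally. These are the crossings of a braid diagram. Between crossings, order the points by height, use the coordinates $(z,x)$, and consider the closed forms
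\[
 \omega^\tau = (1-\tau)\textstyle\sum_j \omega_j + \tau\,\iota^*\omega_{FS}, \qquad \tau \in [0,1].
\]
By Lemma \ref{th:tame}, they tame $J$ on each fibre and have class $2c_1$ there. In particular, the induced forms on $Y_{w,w}$ are exact. At a crossing, the two orderings give the same form on the fibre, because $R_\eps$ is symplectic. Composing the transports over the successive intervals, we obtain $K$-equivariant symplectomorphisms $\phi^\tau_\beta$ of $(X_w,\omega^\tau)$, depending smoothly on $\tau$.

We have $\phi^1_\beta = \phi_\beta$. For $\tau = 0$, the coordinates $x$ are constant between crossings. So \emph{$\phi^0_\beta$ is a composition of maps $\id \times R_\eps \times \id$, one for each crossing}. The parameter $\eps$ is positive if the two points pass each other clockwise. As in \cite{ss}, we call this a positive crossing.

\begin{Lemma} \label{th:small}
There is a $\delta>0$, depending only on $G$ and $m$, with the following property. Suppose that $\beta$ has length less than $\delta$, and that all its points stay within distance $\delta$ of $i$. Then $h_\beta$ is defined on $L$. If $\beta$ is also generic, then $L_{\phi_\beta^\tau} \subset Y_{w,w}$ for all $\tau$.
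\end{Lemma}

\begin{proof}
Since \eqref{eq:iota} is smooth, $|D\iota(\dot z,0)| \leq C|\dot z|$ on the compact set where $|z_j - i| \leq 1/2$ for all $j$. Let $(\dot z,v)$ be horizontal for $\omega^\tau$. If $\tau = 0$ then $v = 0$. Otherwise,
\[
 \tau|D\iota(v)|^2 \leq \omega^\tau(v,Jv) = -\tau\,\omega_{FS}\big(D\iota(\dot z,0),D\iota(Jv)\big) \leq \tau C|\dot z|\,|D\iota(v)|.
\]
For $\tau = 1$ this holds with any ordering, so genericity is not needed there. In all cases, the image in $\Gr$ of a horizontal path has length at most $2C\delta$. Finally, \eqref{eq:projection} is an isomorphism as soon as the two subspaces are within a certain fixed distance of each other.
\end{proof}

We call such loops \emph{small}. Rescaling towards $i$ preserves smallness, and eventually makes all loops in a compact family small. Given a coloured braid word, we can for all sufficiently small $\eps>0$ represent it by a small generic loop of length $O(\eps)$, all of whose crossings have parameter $\pm\eps$. The resulting map $\phi = \phi^0_\beta$ of $(M,\sum_j\omega_j)$ depends only on the word and on $\eps$. We call it the \emph{scattering model} of the word.

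\subsection{Areas of strips}

For any ordering of the points, there is an orthogonal decomposition
\[
 \KK = \KK_1 \oplus \Theta_1\KK_2 \oplus \Theta_1\Theta_2\KK_3 \oplus \cdots,
\]
where $\KK_j$ is the complement of $\Theta_jH$. It gives a unitary isomorphism $E \cong \bigotimes_j \det\KK_j$. Let $e_z(\zeta) = \sqrt{y/\pi}\,(\zeta-\bar z)^{-1}$, so that $|e_z|^2$ is the Poisson kernel at $z$. Then
\begin{equation} \label{eq:one-factor}
 \KK_j = \g_0(x_j)\,e_{z_j} \oplus \g_1(x_j)\,e_{z_j} \oplus \g_1(x_j)\,b_{z_j}e_{z_j}.
\end{equation}
So the line bundle $\det\KK_j$ on $M_{\lambda_j}$, with its connection, does not depend on $z_j$. Its Chern form is $K$-invariant, hence equal to $\omega_{\lambda_j}$. We obtain a \emph{product connection} on $E|X_z$, with Chern form $\sum_j\omega_j$.

\begin{Lemma} \label{th:gauge}
Let $m = 2$, with $z_1,z_2$ of the same height. The product connections for the two orderings differ by $d\Phi$, where $\Phi$ is an imaginary function such that $\sup|\Phi| = O(|\eps|\log(1/|\eps|))$ as $\eps \to 0$.
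\end{Lemma}

\begin{proof}
The projection connection on $E$ exceeds the first product connection by a one-form $\alpha$, namely the trace over $\KK_2$ of the compression of $\Theta_1^{-1}d\Theta_1 = \ad(\gamma^{-1}d\gamma)$, where $\gamma = \gamma_{z_1,x_1}$. By \eqref{eq:one-factor},
\[
 \alpha = \int_\R \mathrm{tr}\big((1+\ad x_2)\ad(\gamma^{-1}d\gamma)\big)\,|e_{z_2}|^2 = \int_\R (x_2,\gamma^{-1}d\gamma)\,|e_{z_2}|^2.
\]
If $dx_1 = [\xi,x_1] = \xi_{-1}-\xi_1$ with $\xi \in \kk$, then $\gamma^{-1}d\gamma = (\bar b_{z_1}-1)\xi_1 + (b_{z_1}-1)\xi_{-1}$ on $\R$. The Poisson integral evaluates $b_{z_1}$ at $z_2$, and $b_{z_1}(z_2) - 1 = -C(1+i\eps/2)$ with $C = 4/(4+\eps^2)$. Using $[dx_1,x_1] = \xi_1+\xi_{-1}$ and $(dx_1,x_1) = 0$, we find
\[
 \alpha = -C\,(dx_1,\nu),
\]
with $\nu$ as in \eqref{eq:nu}. For the other ordering, $\alpha' = -C\,(dx_1',\nu)$ with the same $\nu$.

Put $n = (A-i\eps)^{-1}\eta$. Then $\eta' = (A+i\eps)n$, $x_1'-x_1 = 2i\eps n$ and $\nu = -(A^2+\eps^2)n$. We have $(dn,A^2n) = -\frac12 d(An,An) + (d\mu,[n,An])$. Hence
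\begin{equation} \label{eq:difference}
 \alpha - \alpha' = -2i\eps C\,\big(dn,(A^2+\eps^2)n\big) = i\eps C\,d(\eta,\eta) + C\,(d\mu,[\eta,\eta']).
\end{equation}
The first term on the right has a primitive of size $O(\eps)$. The two connections have equal curvature, so the second term is closed. It is $K$-invariant, so it has a $K$-invariant primitive, and we must bound the oscillation of that function.

Invariance of the primitive says that $([\xi,\mu],[\eta,\eta']) = 0$ for all $\xi$, which means that $[\eta,\eta'] \in \ker A$. Decompose $\eta = \sum_t \eta_t$ according to the eigenvalues $t$ of $A$. Then $\eta_{-t} = \eta_t^*$, and $\eta' = \sum_t c_t\eta_t$ with $c_t = (t+i\eps)/(t-i\eps)$. Only opposite eigenvalues contribute to the component in $\ker A$, so
\[
 [\eta,\eta'] = \sum_{t>0} (c_{-t}-c_t)\,[\eta_t,\eta_{-t}], \qquad |c_{-t}-c_t| = \frac{4|t\eps|}{t^2+\eps^2}.
\]
Now move along a real analytic path in $M$, and let $t_l(s)$ be the analytic branches of eigenvalues of $A(s)$. We have $(\dot\mu,[\eta_t,\eta_{-t}]) = \langle \dot A\eta_t,\eta_t\rangle$. By first order perturbation theory, the compression of $\dot A$ to the $t$-eigenspace has as eigenvalues the derivatives of the branches through $t$. Therefore
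\begin{equation} \label{eq:bound}
 |(\dot\mu,[\eta,\eta'])| \leq |\eta|^2 \sum_l \frac{4|t_l\eps|}{t_l^2+\eps^2}\,|\dot t_l|.
\end{equation}
Any two points of $M$ lie in a common translate of the open Schubert cell. Join them by a straight segment in that cell. Then $\det(A(s)-t)$ is a rational function of $s$ whose degree is bounded in terms of $G$. So each branch takes each value, with finitely many exceptions, a bounded number of times. The integral of \eqref{eq:bound} along the segment is thus at most a constant times $\int_0^2 t|\eps|(t^2+\eps^2)^{-1}dt$, which is $O(|\eps|\log(1/|\eps|))$.
\end{proof}

Write $P = X_w \times \bar X_w$. By a \emph{strip} for a pair of Lagrangians we mean a map $u$ from $\R \times [0,1]$, not necessarily holomorphic, with one boundary component on each Lagrangian and with both ends at intersection points.

\begin{Proposition} \label{th:area}
Fix a coloured braid word, and let $\phi$ be its scattering model. If $\eps$ is sufficiently small, every strip $u$ in $P$ for the pair $(L,L_\phi)$ satisfies
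\[
 \Big| \int u^*\omega^0 - u \cdot D \Big| < \frac{1}{10}.
\]
This remains true after a sufficiently small Hamiltonian perturbation of $\phi$.
\end{Proposition}

\begin{proof}
We lift $\phi$ to a unitary automorphism $\hat\phi$ of $E|X_w$ which preserves the product connection. Between crossings, keep $x$ fixed and identify the lines $\det\KK_j$ by \eqref{eq:one-factor}. The resulting unit vector in $\Lambda^rH$ depends smoothly on $z \in \HH^m$, so it moves by $O(\eps)$. At a crossing, the two product connections differ only in the factor $\det(\KK_j \oplus \Theta_j\KK_{j+1})$, and we apply the gauge transformation from Lemma \ref{th:gauge}. Altogether, for unit vectors $e \in E_g$, the function
\[
 \chi(g) = \langle e,\hat\phi(e) \rangle_{\Lambda^rH}
\]
converges uniformly to $1$ as $\eps \to 0$. A small Hamiltonian perturbation has a lift close to the identity, so it changes $\chi$ only slightly.

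Give $E \boxtimes \bar E$ the connection induced by the product connections. In the trivialization $\theta/|\theta|$ over $Y_{w,w}$, the connection form is $-2\pi i$ times a primitive $\varpi$ of $\omega^0$, and Stokes' theorem gives $\int u^*\omega^0 = u \cdot D + \int_{\partial u}\varpi$. Along $L$ the section $\theta$ is the identity, so $\varpi|L = 0$. Along $L_\phi$ we have $\theta = \chi\hat\phi$ with $\hat\phi$ parallel, so $\varpi|L_\phi = -d(\arg\chi)/2\pi$. Hence the boundary term tends to zero uniformly.
\end{proof}

\section{Floer cohomology and the Markov moves}

After recalling the facts from Floer theory that we use, we define the invariant and check the two Markov moves. All gradings in this section are relative; the absolute grading is the subject of Section \ref{sec:gradings}.

\subsection{Background} \label{sec:background}

Let $Y$ be a Stein manifold with an exact symplectic form which tames the complex structure, and let $L_0,L_1$ be closed simply connected Lagrangians. Then $HF(L_0,L_1)$ is defined by using tame almost complex structures which are standard outside a compact set. It is \emph{deformation invariant}: it does not change in a smooth one-parameter family of such data, with plurisubharmonic exhausting functions forming a proper function on the total space. The K\"ahler case is discussed in \cite[Section 4]{ss}, and the tame case is no harder. Locally in the parameter, the maximum principle confines all holomorphic strips to one compact sublevel set. On that set, Moser's argument reduces the deformation to a small change of almost complex structure and to Hamiltonian isotopies of the $L_k$.

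Now let $P$ be closed and simply connected, with $[\omega] = 2c_1$ and minimal Chern number at least $2$. Closed simply connected Lagrangians in $P$ are monotone, with minimal Maslov number at least $4$, so Floer cohomology is again defined \cite{oh}. Say that a transverse pair $(L_0,L_1)$ is \emph{nearly integral} if the area of every strip $u$ is within $1/10$ of an integer $k(u)$. Then $k$ is additive under concatenation, and nonnegative on holomorphic strips. Counting strips with weight $q^{k(u)}$ gives a complex $CF_q(L_0,L_1)$ over $\F[q]$. Its homotopy type is independent of the tame almost complex structure, because the continuation maps and homotopies also count strips of nonnegative area.

Take a scattering model $\phi$, slightly perturbed to achieve transversality. By Proposition \ref{th:area}, $(L,L_\phi)$ is nearly integral, with $k(u) = u \cdot D$. If the almost complex structure is standard near $D$, a holomorphic strip has $u \cdot D = 0$ exactly when it avoids $D$. Hence
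\begin{equation} \label{eq:q-zero}
 CF_q(L,L_\phi)/q \text{ computes } HF(L,L_\phi) \text{ in } Y_{w,w}.
\end{equation}
The quadratic volume form $\theta^{-1}$ gives this group a relative $\Z$-grading. The degrees of the ends of any strip $u$ in $P$ differ by $\mathrm{ind}(u) - k(u)$. So the left side of \eqref{eq:q-zero}, including its grading, depends only on the symplectic manifold $P$ and the two Lagrangians. It no longer refers to $D$ or $J$.

Finally, suppose that $P = N \times Q$, and take $L_0 = \Lambda$ and $L_1 = \Lambda_N \times \Lambda_Q$. For $\ell>0$, consider pairs of pseudoholomorphic maps
\begin{equation} \label{eq:quilt}
\begin{aligned}
 & u: \R \times [0,1] \to N, \qquad v: \R \times [0,\ell] \to Q, \\
 & (u,v)(s,0) \in \Lambda, \qquad u(s,1) \in \Lambda_N, \qquad v(s,\ell) \in \Lambda_Q.
\end{aligned}
\end{equation}
These are the quilted Floer trajectories of Wehrheim and Woodward, with widths $1$ and $\ell$. They are regular for generic almost complex structures, after a small generic Hamiltonian perturbation which can be absorbed into $\Lambda$ \cite{ww2}. The resulting complexes for different $\ell$ are homotopy equivalent. The equivalences and homotopies count pairs as in \eqref{eq:quilt}, in which the width and the almost complex structures depend on $s$ \cite[Section 5.3]{ww}. After reparametrizing $v$, any such pair is a strip in $P$ of nonnegative area. In the nearly integral case we can therefore insert the weights $q^k$ everywhere. We conclude that \emph{$CF_q(L_0,L_1)$, with its relative grading, can be computed from \eqref{eq:quilt} for any $\ell$}.

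\subsection{Definition of the invariant}

\begin{Definition}
Let $(\kappa,\lambda)$ be the closure of a coloured braid, represented by a small loop $\beta$ based at $w$. Then
\[
 \Kh_G(\kappa,\lambda) = HF(L,h_\beta(L)),
\]
taken in the exact K\"ahler manifold $Y_{w,w}$.
\end{Definition}

\begin{Proposition} \label{th:markov-1}
This group depends only on the free homotopy class of $\beta$. In particular, it is invariant under Markov moves of type I. It can be computed from the scattering model of any word for the braid, as in \eqref{eq:q-zero}.
\end{Proposition}

\begin{proof}
By rescaling towards $i$, two freely homotopic small loops are homotopic through small loops. By Lemma \ref{th:small}, such a homotopy gives a family of triples $(Y_{w,w},L,h_\beta(L))$, to which deformation invariance applies. The last statement follows in the same way from the family $(\omega^\tau,L,L_{\phi_\beta^\tau})$.
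\end{proof}

\subsection{Stabilization}

\begin{Proposition} \label{th:markov-2}
As a relatively graded group, $\Kh_G$ is invariant under Markov moves of type II, of either sign.
\end{Proposition}

\begin{proof}
Let $\phi$ be the scattering model of a word on $m$ strands. Add a strand of colour $\lambda_m$ above the others, and append a crossing between the top two strands. The new scattering model is
\[
 \phi' = (\id \times R) \circ (\phi \times \id), \qquad R = R_{\pm\eps}.
\]
Take $\eps$ so small that Proposition \ref{th:area} applies to both words. Replace $\phi$ by a small generic Hamiltonian perturbation, and keep the formula for $\phi'$. Put
\[
 N = \textstyle\prod_{j<m} (M_{\lambda_j} \times \bar M_{\lambda_j}), \qquad Q = M_{\lambda_m} \times \bar M_{\lambda_m},
\]
with diagonals $\Lambda_N$ and $\Lambda_Q$. The compactifications belonging to the two words are the symplectic manifolds $N \times Q$ and $N \times Q \times Q$.

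The symplectomorphism $(x',x) \mapsto (x',\phi(x))$ takes $(L,L_\phi)$ to
\[
 (\Lambda,\ \Lambda_N \times \Lambda_Q), \qquad \text{where } \Lambda = \{(x,\phi(x))\}.
\]
Similarly, $(x',x) \mapsto (x',(\phi \times \id)(x))$ takes the new pair to $(\Lambda \times \Lambda_Q,\,L_{\id \times R})$. By Lemma \ref{th:exchange}(ii), this is
\begin{equation} \label{eq:new-pair}
 (\Lambda \times \Lambda_Q,\ \Lambda_N \times \mathrm{graph}(S)).
\end{equation}
A strip for \eqref{eq:new-pair} is a triple $(u,v,v')$ such that
\[
 (u,v)(s,0) \in \Lambda, \quad v'(s,0) \in \Lambda_Q, \quad u(s,1) \in \Lambda_N, \quad v'(s,1) = S(v(s,1)).
\]
Extend $v$ to $\R \times [0,2]$ by setting $v(s,t) = S^{-1}(v'(s,2-t))$ for $t \geq 1$. Since $S(\Lambda_Q) = \Lambda_Q$, the pair $(u,v)$ satisfies the boundary conditions in \eqref{eq:quilt} with $\ell = 2$. This unfolding is a bijection on intersection points, and it preserves areas because $S$ is antisymplectic.

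Choose regular almost complex structures for \eqref{eq:quilt} with $\ell = 2$, and let $J_t$, $t \in [0,2]$, be those on $Q$. On the two copies of $Q$ in \eqref{eq:new-pair}, use $J_t$ and $-S_*J_{2-t}$ respectively. Then unfolding is a bijection on holomorphic strips: the extended map $v$ is continuous and piecewise holomorphic, hence smooth. It also identifies the linearized operators. So $CF_q$ of the new pair is the complex defined by \eqref{eq:quilt} for the old pair with $\ell = 2$, and that is homotopy equivalent to $CF_q$ of the old pair. Now set $q = 0$ and use \eqref{eq:q-zero}.
\end{proof}

Markov's theorem applies to coloured links, the colours being carried along by the moves. We have therefore proved Theorem \ref{th:main} up to a shift of the grading.

\section{Further properties}

We first fix the absolute grading. We then describe a spectral sequence of Lee type, compare with \cite{ss} in rank one, and prove Theorem \ref{th:detect}.

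\subsection{Gradings} \label{sec:gradings}

Let $o \in X_z$ be the point with $p_j = x_j = \lambda_j$ for all $j$. It is an isolated fixed point of $T$, so all our transport maps preserve it. The weights of $T$ on its tangent space $\bigoplus_j \g_1(\lambda_j)$ are positive roots. Hence equivariant linear maps of that space are complex linear, and invariant two-forms have type $(1,1)$. In particular, the derivative $U$ of $\phi_\beta^\tau$ at $o$ is unitary. At $(o,o)$, the squared phase of the graph is $\det(U)^2$ times that of $L$. An absolute grading is thus specified by a real number $\vartheta$ with $e^{2\pi i\vartheta} = \det(U)^2$. If $U$ has eigenvalues $e^{i\varphi_l}$ with $0<\varphi_l<2\pi$, the usual index formula reads
\begin{equation} \label{eq:index}
 \deg(o) = \vartheta + \textstyle\sum_l (2 - \varphi_l/\pi).
\end{equation}

Let $n_{jk}$ be the number of roots which take the value $1$ on both $\lambda_j$ and $\lambda_k$. Label the points continuously along $\beta$, and let $U_s$ be the derivative at $o$ of the transport up to time $s$, in the coordinates $p$. Then
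\begin{equation} \label{eq:phase}
 s \longmapsto \det(U_s)^2 \prod_{j<k} \Big(\frac{z_k(0)-z_j(0)}{z_k(s)-z_j(s)}\Big)^{2n_{jk}}
\end{equation}
is a path in $\C^*$ from $1$ to $\det(U)^2$. We define $2\pi\vartheta$ to be its total change of argument. This is continuous in $\beta$ and $\tau$, so Proposition \ref{th:markov-1} holds with absolute gradings. The shift in the Introduction is
\begin{equation} \label{eq:shift}
 d(\beta) = \textstyle\sum_\lambda d_\lambda\,(m_\lambda + \mathrm{wr}_\lambda),
\end{equation}
where $m_\lambda$ is the number of strands of colour $\lambda$, and $\mathrm{wr}_\lambda$ is the writhe of the braid they form. It is invariant under conjugation. A positive stabilization of colour $\lambda$ increases it by $2d_\lambda$, and a negative one leaves it unchanged. It remains to show that the isomorphism in Proposition \ref{th:markov-2} raises degrees by the same amounts.

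By \eqref{eq:triangular}, the Jacobian of $x \mapsto p$ at $o$ is $\prod_{j<k} b_{z_j}(z_k)^{n_{jk}}$. For a scattering model, its numerators cancel the denominators in \eqref{eq:phase}. Between crossings, \eqref{eq:phase} is then a constant multiple of $\prod_{j<k} (z_k - \bar z_j)^{-2n_{jk}}$, so $\vartheta = O(\eps)$.

In the proof of Proposition \ref{th:markov-2}, begin the perturbation of $\phi$ by composing it with a generic element of $T$ close to the identity. Then $o$ is a transverse intersection point, and a further small perturbation does not affect its degree. It suffices to compare the degrees of this point for the two words. The new derivative is $U' = (1 \oplus DR)(U \oplus 1)$, and $\vartheta' - \vartheta$ is the small lift of $\det(DR)^2$. By Lemma \ref{th:exchange}(i), $DR$ is the identity on the diagonal copy of $\g_1(\lambda)$, and multiplication by $(2 \pm i\eps)/(2 \mp i\eps)$ on the antidiagonal one.

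By Lemma \ref{th:exchange}(ii), for an arbitrary unitary $U$, the map $U'$ has eigenvalue $1$ only if $U$ does. The unitary maps without eigenvalue $1$ form a connected set. So the difference of the two values of \eqref{eq:index} is independent of $(U,\vartheta)$. To evaluate it, take $U = e^{-i\varphi}$ with $0 < \varphi \ll \eps$, and $\vartheta$ close to $0$. In \eqref{eq:index}, an eigenvalue with small positive argument then contributes $2$, and one with small negative argument contributes $0$. The map $U'$ has $d_\lambda$ eigenvalues close to $(2 \pm i\eps)/(2 \mp i\eps)$, and by first order perturbation theory all the others have negative argument. So the difference is $2d_\lambda$ for a positive crossing and $0$ for a negative one. This completes the proof of Theorem \ref{th:main}.

For the unknot, the one-stranded braid gives $\Kh^*_G = H^{*+d_\lambda}(M_\lambda;\F)$.

\subsection{A deformation}

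Inverting $q$ has the same effect as Lee's deformation of Khovanov homology \cite{lee}.

\begin{Proposition} \label{th:lee}
There is a spectral sequence which starts with $\Kh_G(\kappa,\lambda) \otimes \F[q,q^{-1}]$, and converges to a free module of rank $\prod \dim V_\lambda$, the product being over the components of $\kappa$.
\end{Proposition}

\begin{proof}
Give $q$ degree $1$, and filter $CF_q(L,L_\phi)[q^{-1}]$ by powers of $q$. The rank of its cohomology is the dimension of $HF(L,L_\phi)$ in $P$. By Lemma \ref{th:exchange}(i), $R_\eps$ extends smoothly to $1/\eps = 0$, where it is the transposition of the two factors. So $\phi$ is Hamiltonian isotopic to the permutation of factors underlying the braid. The transposition also has property (ii) of that Lemma. The K\"unneth formula and the unfolding argument of Proposition \ref{th:markov-2} now reduce the computation to one copy of the identity map of $M_\lambda$ for each cycle of the permutation. The Floer cohomology of the identity is $H^*(M_\lambda;\F)$ \cite{floer}.
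\end{proof}

\subsection{Rank one}

\begin{Proposition} \label{th:rank-one}
For $G = PGL_2$ with its unique colour, $\Kh_G(\kappa)$ is isomorphic as a vector space to $\Kh_{\mathrm{symp}}(\kappa;\F)$.
\end{Proposition}

\begin{proof}
Let $\mathcal{S}$ be the affine space of monic polynomials $F(\zeta)$ of degree $m$ with coefficients in $\mathfrak{gl}_2$. The slice of \cite{ss} is the subspace where the roots of $\det F$ have sum zero, and its adjoint quotient map is $F \mapsto \det F$. Translation of $\zeta$ identifies $\mathcal{S}$ with the product of the slice and $\C$. Regarding $F$ as a rational map to $PGL_2$ identifies the fibre over $(z,\bar w)$ with $Y_{z,w}$ \cite[Section 4]{kamnitzer}.

Let $\rho$ be the antiholomorphic involution which acts on each coefficient by
\[
 \begin{pmatrix} a & b \\ c & d \end{pmatrix} \longmapsto \begin{pmatrix} \bar d & -\bar c \\ -\bar b & \bar a \end{pmatrix}.
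\]
We call its fixed points real. They are the polynomials with quaternionic coefficients, and the real locus of $Y_{w,w}$ is $L$. The K\"ahler potential in \cite[Section 5]{ss} is a sum of functions of the individual matrix entries, which we may choose to be radial. Then $\rho$ reverses the K\"ahler form. Let $\Omega$ be the product of that form with the standard one on $\C$.

Suppose that the $w_j$ have distinct real parts, and join each $w_j$ to $\bar w_j$ by a vertical segment. We claim that the iterated vanishing cycle which \cite{ss} attaches to this matching can be taken to be $L$. It is constructed by shrinking one segment to a point $c \in \R$, transporting the previous Lagrangian into the singular locus $\{F(c) = 0\}$ of the resulting fibre, forming the relative vanishing cycle, and transporting back. We use conjugation-invariant configurations throughout, so that all transport maps commute with $\rho$. By induction, the Lagrangian in the singular locus is the set $Z$ of its real points.

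For real $F$ and $\zeta$, the number $\det F(\zeta)$ is the squared norm of the quaternion $F(\zeta)$. So the real points over a compact set of configurations form a compact set, and all real points of the singular fibre lie in $Z$. Transport towards the singular fibre therefore carries every real point into $Z$ in the limit. Thus the real locus of a nearby fibre is contained in the vanishing cycle. Both are closed connected $2m$-manifolds, so they are equal. Transporting back preserves the real locus, which proves the claim.

It remains to compare the two transports along $\beta$. Let $\mathcal{U} \subset \mathcal{S}$ be the open set where $\det F$ has $m$ roots in each open half plane. Our embedding extends to a holomorphic map
\[
 (\iota,\iota \circ \rho): \mathcal{U} \longrightarrow \Gr \times \overline{\Gr}, \qquad \iota(F) = (\zeta+i)^{-2m}\det(F)\Ad(F)H.
\]
This is an immersion. Indeed, if $\dot F$ is in the kernel of the derivative, then $F^{-1}\dot F$ is regular in both half planes and vanishes at $\infty$, so $\dot F = 0$. Our form thus extends to a K\"ahler form $\Omega'$ on $\mathcal{U}$, which $\rho$ reverses. In particular $L$ is Lagrangian for every convex combination of $\Omega$ and $\Omega'$.

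Take a compact neighbourhood in $\mathcal{U}$ of the set of real points whose roots lie within $1/2$ of $\pm i$. The simultaneous resolution is proper over $\mathcal{S}$, and submersive over the space of ordered roots \cite[Section 2]{ss}. So on this neighbourhood, every velocity $\dot z$ has a lift of length at most $C|\dot z|$, uniformly for all the convex combinations. The horizontal lift is the shortest one. If $\beta$ is small enough, the transport of $L$ along $\beta$ is therefore defined for all these forms, and by deformation invariance they give the same Floer cohomology.

For $\Omega$, the outcome is Lagrangian isotopic to the rescaled transport used in \cite{ss}, as one sees by carrying the intermediate Lagrangians to the last fibre by rescaled transport. Finally, an isotopy of the plane turns our matching into the concentric one of \cite{ss}, and our loop into one which braids the left endpoints only.
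\end{proof}

\subsection{Levi subgroups and the unknot}

We use the following localization theorem \cite[Theorem 1.3]{ahm}, which extends results of \cite{ss2,large}.

\medskip
\noindent\emph{Let $Y$ be an exact symplectic manifold which is convex at infinity, with compact exact Lagrangians $L_0,L_1$. Take a symplectic involution preserving both, whose fixed set has finitely many components. For each component $Z$ meeting both Lagrangians, let $\NN$ be its normal bundle, and $\NN_k$ that of $L_k \cap Z$ in $L_k$. Suppose that for some $n$, the bundle $\NN \oplus \C^n$ has a Lagrangian subbundle whose restrictions to $L_0 \cap Z$ and $L_1 \cap Z$ are homotopic, through Lagrangian subbundles, to $\NN_0 \oplus \R^n$ and $\NN_1 \oplus i\R^n$. Then}
\begin{equation} \label{eq:smith}
 \dim HF(L_0,L_1) \geq \textstyle\sum_Z \dim HF(L_0 \cap Z,L_1 \cap Z).
\end{equation}

Fix any minuscule coweight $\lambda_0$ of $G$. Let $G' \subset G$ be its centralizer, a Levi subgroup with Lie algebra $\g_0(\lambda_0)$, and let $G_a$ be the simple factors of the adjoint group of $G'$. A \emph{refinement} $\lambda'$ of a colouring $\lambda$ assigns to each component of $\kappa$ a $G'$-dominant element in the $W$-orbit of its colour. The projection $\lambda'_a$ of such an element to $G_a$ is minuscule or zero. We write $\kappa_a$ for the sublink on which it is nonzero, and assign the group $\F$ to the empty link.

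\begin{Proposition} \label{th:levi}
For every coloured link,
\[
 \dim\Kh_G(\kappa,\lambda) \geq \sum_{\lambda'} \prod_a \dim\Kh_{G_a}(\kappa_a,\lambda'_a).
\]
\end{Proposition}

\begin{proof}
The circle $\exp(i\R\lambda_0) \subset T$ acts on $Y = Y_{w,w}$, preserving $L$ and $h_\beta(L)$. We apply \eqref{eq:smith} to the involution $\exp(\pi i\lambda_0)$; to meet the convexity hypothesis, one may replace $Y$ by the completion of a large sublevel set of $-\log|\theta|$.

On $M_\lambda$, the involution and the circle have the same fixed set $M_\lambda \cap \g_0(\lambda_0)$, with normal weights $\pm1$. The components of that set are the products $\prod_a M_{\lambda'_a}$, one for each $G'$-dominant $\lambda' \in W\lambda$. A fixed component of $X_w$ is given by a choice of $\lambda'$ for each point $w_j$, and transport carries these choices along the strands. So the fixed components of $Y$ which meet both Lagrangians are the connected sets
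\[
 Z = Y \cap (X' \times \bar X'),
\]
where $X' \subset X_w$ is the component given by a refinement.

For a point of $X' \times \bar X'$, the bundle $\mathcal{P}$ of Lemma \ref{th:kamnitzer} is induced from a $G'$-bundle, which has degree zero for every character of $G'$. By Grothendieck's classification, $\mathcal{P}$ is trivial exactly when all the associated $G_a$-bundles are. So $Z$ is the product of the varieties $Y$ for the groups $G_a$. The deformation from $\tau = 1$ to $\tau = 0$ is equivariant, hence restricts to $Z$. At $\tau = 0$, the symplectic form on $Z$ is a sum of positive multiples of the forms $\omega^0$ for the $G_a$, by \eqref{eq:kks}. The restriction of the scattering model is the product of the scattering models for the $\kappa_a$, by Lemma \ref{th:exchange}(i). By the K\"unneth formula, $Z$ contributes the required term to \eqref{eq:smith}.

We now check the hypothesis on normal bundles. Split the normal bundle of $X'$ in $X_w$ as $N_+ \oplus N_-$, according to the weights of the circle. The corresponding summands of $\NN$ are
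\[
 \NN_+ = \mathrm{pr}_1^*N_+ \oplus \mathrm{pr}_2^*\bar N_-, \qquad \NN_- = \mathrm{pr}_1^*N_- \oplus \mathrm{pr}_2^*\bar N_+.
\]
By \eqref{eq:model}, the class of $\KK$ in equivariant $K$-theory is $\g^m + TX_w - \overline{TX_w}$. Over $X'$, its part of weight one is $N_+ - \bar N_-$, up to a trivial bundle. On $Y$, the map \eqref{eq:projection} is an equivariant isomorphism $\mathrm{pr}_2^*\KK \cong \mathrm{pr}_1^*\KK$. Hence
\[
 \NN_+ - \bar\NN_- = (\mathrm{pr}_1^* - \mathrm{pr}_2^*)(N_+ - \bar N_-) = 0 \in K^0(Z).
\]
So for large $n$ there is an antiunitary isomorphism $\NN_+ \oplus \C^n \to \NN_- \oplus \C^n$. Its graph is a Lagrangian subbundle of $\NN \oplus \C^{2n}$.

A circle-invariant Lagrangian subspace meets $\NN_\pm$ in a complex isotropic subspace, hence trivially. It follows that each $\NN_k$ is also the graph of an antiunitary isomorphism $\NN_+ \to \NN_-$. The constant summands $\R^{2n}$ and $i\R^{2n}$ can be deformed to such graphs as well. Over $L_k \cap Z \cong X'$, any two antiunitary isomorphisms differ by a unitary automorphism. Since $X'$ has only even cells, $K^{-1}(X') = 0$, so that automorphism is homotopic to the identity after increasing $n$. This gives the required homotopies.
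\end{proof}

\begin{proof}[Proof of Theorem \ref{th:detect}]
Fix the knot $\kappa$, and put $e(G,\lambda) = \dim\Kh_G(\kappa,\lambda) - \dim V_\lambda$. Counting the elements of $W\lambda$ gives
\[
 \dim V_\lambda = \textstyle\sum_{\lambda'}\prod_a \dim V_{\lambda'_a}.
\]
Proposition \ref{th:levi}, with $\lambda_0 = \lambda$, and induction on the rank show that $e(G,\lambda) \geq 0$ always. Using the Proposition again, we get $e(G,\lambda) \geq e(G_a,\lambda'_a)$ whenever $\lambda'_a \neq 0$. If $G$ has rank at least two, then $G'$ has a root. That root cannot vanish on all of $W\lambda$, so some $\lambda'_a$ is nonzero. By induction, $e(G,\lambda) \geq \dim\Kh_{PGL_2}(\kappa) - 2$. Proposition \ref{th:rank-one}, the universal coefficient theorem and the main theorem of \cite{as} give
\[
 \dim\Kh_{PGL_2}(\kappa) \geq \dim_\Q\Kh_{\mathrm{symp}}(\kappa;\Q) = \dim_\Q\Kh(\kappa;\Q).
\]
This proves the inequality.

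If $e(G,\lambda) = 0$, then $\Kh(\kappa;\Q)$ has dimension at most two. By Lee's theorem \cite{lee}, it has dimension exactly two and lies in homological degree zero. The exact sequence
\[
 \cdots \to \widetilde{\Kh}{}^j \to \Kh^j \to \widetilde{\Kh}{}^j \to \widetilde{\Kh}{}^{j+1} \to \cdots
\]
then forces both the highest and the lowest degree of the reduced rational homology $\widetilde{\Kh}$ to be zero. So $\widetilde{\Kh}$ has rank one, and $\kappa$ is the unknot by Kronheimer and Mrowka \cite{km}. The converse was shown in Section \ref{sec:gradings}.
\end{proof}

\end{document}
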